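\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}

\title{A second order expansion with applications to the specific heat\\ and fluctuations of the random-cluster model with $q<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A series for a log partition function whose terms have one sign and a bounded first moment gives a twice differentiable pressure and a criterion for asymptotic normality, with no zero-free region required. For the random-cluster model on $\Z^d$ with $0<q<1$ we deduce that the pressure is twice differentiable, and that the numbers of open edges and of clusters in a wired box are jointly asymptotically normal, in every dimension and at every $p$, critical values included.
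\end{abstract}

\section{Introduction}

We give conditions under which the limiting pressure of a sequence of exponential families is twice differentiable at every point, and under which their sufficient statistics are asymptotically normal. We use them to address the order of the phase transition of the random-cluster model of Fortuin and Kasteleyn (1972) with cluster weight $0<q<1$. In every dimension the transition is of neither first nor second order in the sense of Ehrenfest: the specific heat exists at every parameter value and has no jump. It is also the limiting variance in a central limit theorem for the number of open edges.

Conclusions of this kind are usually drawn from the absence of complex zeros of the partition function near the parameter of interest; see Lebowitz, Pittel, Ruelle and Speer (2016). That hypothesis fails at a critical point. We work with real parameters only, and assume that the log partition function is a smooth function minus a series of positive terms. Each term has a size, and we bound only the first moment of the size.

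Two observations lead from one moment to two derivatives. First, the moment bound holds at all nearby parameters. Comparing a term of size $s$ with its values at distance $s^{-1/2}$ then shows that each differentiation costs a factor $\sqrt s$ on average, rather than $s$. A square root gain of this type for percolation clusters is central to Aizenman, Kesten and Newman (1987). Second, the squared logarithmic derivatives of the terms enter the Hessian with a negative sign. Since the pressure is convex, they must be summable.

Let $\Theta\subset\R^r$ be open and convex. For each $n$ let $Y_n$ be an $\R^r$ valued function on a finite nonempty set $\Omega_n$, and put
\[
\psi_n(\theta)=\log\sum_{\omega\in\Omega_n}e^{\theta\cdot Y_n(\omega)},\qquad
P_\theta(\omega)=e^{\theta\cdot Y_n(\omega)-\psi_n(\theta)}.
\]
Let $N_n\to\infty$ be positive numbers and let $\Sigma_n=N_n^{-1}\Cov_\theta(Y_n)$. We call $Y_n$ \emph{asymptotically normal at $\theta$} if $\Sigma_n$ is bounded and
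\[
E_\theta\exp\Bigl(\frac{y\cdot(Y_n-E_\theta Y_n)}{\sqrt{N_n}}\Bigr)-\exp\bigl(\tfrac12y^T\Sigma_ny\bigr)\to0
\qquad\text{for all }y\in\R^r.
\]
In that case $(Y_n-E_\theta Y_n)/\sqrt{N_n}$ converges to $\mathcal N(0,\Sigma)$, with all moments, along any subsequence on which $\Sigma_n\to\Sigma$. We write $\partial_y$ for the derivative in direction $y$, and order symmetric matrices as quadratic forms. A function is \emph{twice differentiable} if it is differentiable and its gradient is Fr\'echet differentiable.

\begin{theorem}\label{main}
Suppose that on $\Theta$
\begin{equation}\label{series}
\psi_n=g_n-\sum_{\gamma\in\Gamma_n}w_\gamma,
\end{equation}
where $\Gamma_n$ is countable, each $\gamma$ has a positive integer size $|\gamma|$, and the functions $g_n$ and $w_\gamma>0$ are of class $C^3$. Suppose that for each compact subset of $\Theta$ there is a constant $M$ such that the following hold on that set, for all $n$ and all unit vectors $y$:
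\begin{enumerate}
\item $|\partial_y^jg_n|\le MN_n$ for $0\le j\le3$.
\item $|\partial_y^j\log w_\gamma|\le M|\gamma|$ for $1\le j\le 3$ and $\gamma\in\Gamma_n$.
\item $\sum_{\gamma\in\Gamma_n}|\gamma|w_\gamma\le MN_n$.
\end{enumerate}
Then:
\begin{enumerate}
\item[(a)] If $\psi_n/N_n\to f$ pointwise on $\Theta$, then $f$ is twice differentiable at every point of $\Theta$, and $\nabla^2f$ is locally bounded.
\item[(b)] $Y_n$ is asymptotically normal at every $\theta$ for which
\begin{equation}\label{tail}
\sum_{\gamma\in\Gamma_n:\,|\gamma|>\varepsilon N_n}w_\gamma(\theta)\to0\qquad\text{for all }\varepsilon>0.
\end{equation}
\item[(c)] Suppose that $\psi_n/N_n\to f$ pointwise and that, at a given $\theta$ and for each $s\ge1$, the quantities
\begin{equation}\label{WA}
W_{n,s}=\frac1{N_n}\sum_{|\gamma|=s}w_\gamma,\qquad
A_{n,s}=\frac1{N_n}\sum_{|\gamma|=s}w_\gamma\,(\nabla\log w_\gamma)(\nabla\log w_\gamma)^T
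\end{equation}
converge as $n\to\infty$ and never exceed their limits. Then \eqref{tail} holds and $\Sigma_n\to\nabla^2f(\theta)$.
\end{enumerate}
\end{theorem}

To see the role of the conditions, suppose first that the sizes are bounded. Then the third derivatives of $\psi_n$ are $O(N_n)$, and all three conclusions follow from Taylor's theorem. In general Conditions 2 and 3 give a termwise bound on the first derivative only. The third derivative of $f$ may fail to exist, as an example in Section~\ref{rc} shows.

Section~\ref{rc} treats the random-cluster model, and Section~\ref{pf} contains the proof of Theorem~\ref{main}.

\section{Edges and clusters in the random-cluster model}\label{rc}

Let $G=(V\cup\partial,E)$ be a finite simple graph with a possibly empty set $\partial$ of boundary vertices, disjoint from $V$, in which every edge has an endpoint in $V$. For a set $\omega\subset E$ of open edges, let $X=|\omega|$. Let $K$ be the number of open clusters contained in $V$, isolated vertices included. Write $\bar p=1-p$ and $\bar q=1-q$. The random-cluster measure is
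\[
\phi(\omega)=\frac1Z\,p^X\bar p^{\,|E|-X}q^K .
\]
It is an exponential family for $Y=(X,K)$, with
\begin{equation}\label{param}
\theta=\bigl(\log(p/\bar p),\log q\bigr),\qquad \psi(\theta)=|E|\log(1+e^{\theta_1})+\log Z .
\end{equation}
The range $(p,q)\in(0,1)^2$ corresponds to $\Theta=\R\times(-\infty,0)$. With $d_v$ the degree of $v$, set
\[
\vol(B)=\sum_{v\in B}(d_v+1)\quad\text{for }B\subset V,\qquad N=\vol(V).
\]
The \emph{wired graph} on a finite subset $V$ of an infinite graph consists of all edges meeting $V$, with their endpoints outside $V$ as the boundary.

For $q\ge1$ the model has been studied in depth; see Grimmett (2006). On $\Z^2$ its specific heat diverges at the critical point when $q=2$ [Onsager (1944)], and its transition is of first order when $q>4$ [Duminil-Copin et al.\ (2021)]. Positive association gives central limit theorems when covariances are summable [Newman (1980)]. For $q=1$, Penrose (2001) proved one for the number of clusters at every $p$.

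For $q<1$ positive association fails, and much less is known. The exponents predicted by den Nijs (1979) imply that the planar pressure should be twice differentiable at the critical point. Br\"and\'en and Huh (2020) proved that the law of $X$ is ultra log-concave when $q\le1$. This gives $\Var(X)\le|E|/4$, so the pressure has a Lipschitz derivative in $\theta_1$ and a second derivative almost everywhere. Their theorem holds for all matroids, and at that level of generality the results below are false. For the uniform matroid of rank $m/2$ on $m$ elements, the second derivative has jumps, at which $X$ has a half-normal limit.

The closest earlier work is that of Bencs, Borb\'enyi and Csikv\'ari (2026). They found a polymer representation of $Z$ with negative activities for $0<q<1$. From it they obtained a series of one sign for $\log Z$ with a uniform tail bound, and deduced that the pressure converges along locally convergent sequences of graphs of bounded degree. The idea of such a representation is theirs, and we build on it. To our knowledge, neither the existence of the specific heat at every $p$ nor a central limit theorem at every $p$ was known for any $0<q<1$ and $d\ge2$.

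\begin{theorem}\label{lattice}
Let $d\ge2$, let $G_n$ be the wired graph on $\{1,\dots,n\}^d\subset\Z^d$, and let $f_d=\lim_n n^{-d}\psi_n$ be the pressure. Then for all $p,q\in(0,1)$:
\begin{enumerate}
\item[(a)] $f_d$ is twice differentiable at $\theta$, and $\nabla^2f_d(\theta)$ is positive definite.
\item[(b)] $n^{-d/2}(X_n-EX_n,\,K_n-EK_n)$ converges in distribution, and with all moments, to $\mathcal N(0,\nabla^2f_d(\theta))$.
\item[(c)] With $\mu_n=EX_n$ and $\sigma_n^2=\Var(X_n)$,
\begin{equation}\label{llt}
\sup_{j\in\Z}\Bigl|\sigma_n\phi(X_n=j)-\frac1{\sqrt{2\pi}}e^{-(j-\mu_n)^2/(2\sigma_n^2)}\Bigr|\to0 .
\end{equation}
\end{enumerate}
\end{theorem}

A change of boundary condition alters $\psi_n$ by $O(n^{d-1})$, so $f_d$ is the usual pressure. The specific heat $\partial^2f_d/\partial\theta_1^2$ is a derivative, and hence has no jumps by Darboux's theorem. Most of Theorem~\ref{lattice} does not depend on the lattice.

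\begin{theorem}\label{general}
Let $G_n$ be any sequence of graphs as above with $N_n\to\infty$.
\begin{enumerate}
\item[(a)] If $N_n^{-1}\log Z_n$ converges for all $(p,q)\in(0,1)^2$, then the limit is twice differentiable on $(0,1)^2$.
\item[(b)] Fix $p,q\in(0,1)$ and suppose that either
\begin{enumerate}
\item[(i)] the largest volume of an open cluster contained in $V_n$ is $o(N_n)$ in probability, or
\item[(ii)] the $G_n$ are wired graphs on finite subsets of one infinite, connected, locally finite, quasi-transitive graph.
\end{enumerate}
Then $(X_n,K_n)$ is asymptotically normal. If no vertex of $V_n$ has degree zero, then $\sigma_n^2$ is of exact order $N_n$ and \eqref{llt} holds.
\end{enumerate}
\end{theorem}

Part (a) cannot be improved to three derivatives. Consider $\Delta$-regular graphs of growing girth, with $\Delta\ge3$, and put $w=p/\bar p$ and $w_c=q/(\Delta-2)$. Bencs, Borb\'enyi and Csikv\'ari [(2026), Theorem 1.1 and Section 2.3] show that the pressure is $\min_{\rho\ge1}F(\rho,w)$ for an explicit analytic $F$. The minimum is at $\rho=1$ for $w\le w_c$, and at the unique critical point $\rho>1$ otherwise. Their formula gives
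\[
\partial_\rho F(1+x,w)=x\bigl\{c_1x-c_2(w-w_c)+O\bigl(x^2+(w-w_c)^2\bigr)\bigr\}
\]
with $c_1,c_2>0$. So near $w_c$ the pressure is $F(1,w)-(c+o(1))(w-w_c)_+^3$ with $c>0$.

We do not prove that $\nabla^2f_d$ is continuous, and we obtain no rate of convergence. For free or periodic boundary conditions our central limit theorem requires (i), except for free boxes in $\Z^2$. Those are covered at every $p$ by planar duality, which maps $(X,K)$ in a wired box to $(|E|-X,\,X+K+1-|V|)$ in a free one.

To verify Condition 2 we need the polymer activities as polynomials of controlled degree with nonnegative coefficients in $p,\bar p,q,\bar q$. We construct them in this form and give a complete proof of the representation.

Fix a total order on the vertices. Replace each edge by two opposite arcs, and let all arcs be open independently with probability $p$. Write $\vec E$ for expectation in this directed model. For $u\in U\subset V$, the \emph{search from $u$ in $U$} is the depth first search that starts at $u$, follows open arcs, stays in $U$, and tries neighbors in the fixed order. Let $B(u,U)$ be the set that it visits. Call a visited vertex $x$ \emph{sealed} if no open arc leads from the subtree of the search tree rooted at $x$ to any vertex of $G$ outside that subtree. Let $\kappa(u,U)$ be the number of sealed vertices other than $u$. For nonempty $B\subset V$ with least element $u$, define
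\begin{equation}\label{activity}
a(B)=\bar q\,\vec E\bigl[q^{\kappa(u,B)};\ B(u,B)=B,\ \text{no open arc leaves }B\bigr].
\end{equation}
The integrand depends only on the arcs with tail in $B$. Summing over their states writes $a(B)$ as a sum of monomials
\begin{equation}\label{monomials}
p^i\bar p^{\,j}q^k\bar q\qquad\text{with } i+j+k+1\le\vol(B).
\end{equation}

Let $E_p$ denote expectation for independent bond percolation on $G$. For $U\subset V$ let $k_U$ be the number of open clusters contained in $U$, and put $Z(U)=E_p\,q^{k_U}$. Thus $Z(\varnothing)=1$ and $Z(V)=Z$. We abbreviate $U\setminus\{u\}$ to $U-u$.

\begin{lemma}\label{recursion}
If $u$ is the least element of $U\subset V$, then
\[
Z(U)=Z(U-u)-\sum_{B:\,u\in B\subset U}a(B)\,Z(U\setminus B).
\]
\end{lemma}

\begin{proof}
Let $U^c$ be the complement of $U$ in $V\cup\partial$. For $x\in U$ and $S\subset U^c$, write $x\to_US$ if in the undirected model there is an open path from $x$ to $S$ with all vertices but the last in $U$. For every $u\in U$,
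\begin{equation}\label{unwire}
q^{k_U}=q^{k_{U-u}}\bigl(1-\bar q\,\one(u\not\to_UU^c)\bigr).
\end{equation}

We prove a stronger identity by induction. A \emph{test for $U$} is a triple $(b,x,S)$, where $bx\in E$, $S\subset U^c$ and $b\in U^c\setminus S$. We call $S$ its target. The test \emph{fails in $U$} if $x\in U$, the edge $bx$ is open and $x\to_US$. Otherwise it passes. A test for $U$ is also a test for every subset of $U$. For a family $\cT$ of tests for $U$ with distinct edges, set
\[
\Phi(U,\cT)=E_p\bigl[q^{k_U};\ \cT\text{ passes in }U\bigr],
\]
where a family passes if each of its members does.

Let $u\in U$ be arbitrary, and let $S\subset U^c$ contain the targets of all tests in $\cT$. Write $B=B(u,U)$ and $\kappa=\kappa(u,U)$, and let $I_S$ be the indicator that no open arc goes from $B$ to $S$. We claim that
\begin{align}
E_p\bigl[q^{k_{U-u}};\ u\not\to_US,\ \cT\text{ passes in }U\bigr]&=\vec E\bigl[q^{\kappa}I_S\,\Phi(U\setminus B,\cT)\bigr],\label{claim1}\\
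E_p\bigl[q^{k_U};\ u\not\to_US,\ \cT\text{ passes in }U\bigr]&=\vec E\bigl[q^{\kappa+\one(u\text{ sealed})}I_S\,\Phi(U\setminus B,\cT)\bigr].\label{claim2}
\end{align}
For a given $U$, \eqref{claim1} implies \eqref{claim2}. Indeed, subtract $\bar q$ times \eqref{claim1} with target $U^c$ from \eqref{claim1} with target $S$. Then use \eqref{unwire} on the left, and on the right the fact that $u$ is sealed exactly when $I_{U^c}=1$.

We also need a rule for removing one test. Let $\tau=(b,x,S)$ be a test for $U$ with $x\in U$, whose edge is not used by $\cT$ and whose target contains all targets of $\cT$. As $b\notin S$, neither the event $x\to_US$ nor the event that $\cT$ passes depends on the state of $bx$. On $\{x\to_US\}$, the test $\tau$ passes exactly when $bx$ is closed, and $k_U$ does not depend on $bx$. Off this event $\tau$ always passes. Therefore
\begin{equation}\label{onetest}
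\Phi(U,\cT\cup\{\tau\})=\bar p\,\Phi(U,\cT)+p\,E_p\bigl[q^{k_U};\ x\not\to_US,\ \cT\text{ passes in }U\bigr].
\end{equation}

Now assume \eqref{claim2} for all sets smaller than $U$. Let $x_1<\dots<x_m$ be the neighbors of $u$ in $U$, and let $\tau_i=(u,x_i,S)$. These are tests for $U-u$, and their edges differ from those of $\cT$. The event $u\not\to_US$ occurs exactly when all edges from $u$ to $S$ are closed and $\tau_1,\dots,\tau_m$ pass in $U-u$. On this event no path witnessing the failure of a test in $\cT$ can contain $u$. So $\cT$ passes in $U$ if and only if it passes in $U-u$. With $e(u,S)$ the number of edges from $u$ to $S$, the left side of \eqref{claim1} is thus
\[
\bar p^{\,e(u,S)}\,\Phi\bigl(U-u,\cT\cup\{\tau_1,\dots,\tau_m\}\bigr).
\]
The first factor is the probability that no open arc goes from $u$ to $S$.

Remove $\tau_1,\dots,\tau_m$ in turn, starting with the set $U'=U-u$. Let $\cT_i=\cT\cup\{\tau_{i+1},\dots,\tau_m\}$. If $x_i\notin U'$, then $\tau_i$ passes and can be dropped. If $x_i\in U'$, then \eqref{onetest} and \eqref{claim2} for $U'$ give
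\[
\Phi(U',\cT_{i-1})=\bar p\,\Phi(U',\cT_i)+p\,\vec E\bigl[q^{\kappa(x_i,U')+\one(x_i\text{ sealed})}I'_S\,\Phi(U'\setminus B',\cT_i)\bigr],
\]
where $B'=B(x_i,U')$ and $I_S'$ indicates that no open arc goes from $B'$ to $S$.

This is one step of the search from $u$, with $U'$ the set of unvisited vertices. With probability $\bar p$ the arc from $u$ to $x_i$ is closed and $U'$ is unchanged. With probability $p$ it is open, the subtree of $x_i$ is the search from $x_i$ in $U'$, and $U'$ becomes $U'\setminus B'$. Earlier steps involve no arc with tail in $U'$, so this search is independent of them. Whether a vertex of $B'$ is sealed depends only on its own subtree and the arcs leaving it. After $m$ steps the accumulated factors therefore multiply to $q^\kappa I_S$. This proves \eqref{claim1}, including the initial case $U=\{u\}$, where $m=0$.

Finally take $u=\min U$, $S=U^c$ and $\cT=\varnothing$. By \eqref{unwire} and \eqref{claim1},
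\[
Z(U-u)-Z(U)=\bar q\,\vec E\bigl[q^\kappa I_{U^c}Z(U\setminus B)\bigr].
\]
Splitting the expectation according to the value of $B$ gives the lemma.
\end{proof}

For a nonzero vector $\alpha=(\alpha_v)_{v\in V}$ of nonnegative integers let $|\alpha|=\sum_v(d_v+1)\alpha_v$. Put $\lambda=\bar q/q$. Sums and products over $C$ below run over the open clusters contained in $V$.

\begin{lemma}\label{expansion}
We have $-\log Z=\sum_\alpha b_\alpha$, where $b_\alpha$ is a finite sum of monomials $p^i\bar p^{\,j}q^k\bar q^{\,l}$ of degree at most $|\alpha|$, with positive coefficients not depending on $p$ or $q$. The sum $b_\alpha$ is determined by the activities $a(B)$ with $B$ inside the support of $\alpha$. For $v\in V$ and $L>0$,
\begin{align}
\sum_\alpha\alpha_vb_\alpha&=\lambda\,\phi(v\text{ is not connected to }\partial)\le\lambda,\label{mass}\\
\sum_{|\alpha|>L}b_\alpha&\le\frac{2\lambda(1+\lambda)}{L^2}\,E_\phi\sum_C\vol(C)^2.\label{large}
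\end{align}
\end{lemma}

\begin{proof}
For $z\in[0,1]^V$ write $z^B=\prod_{v\in B}z_v$ and $\xi_B=a(B)z^B$. Let
\[
\Xi_U=\sum_{\mathcal B}\prod_{B\in\mathcal B}(-\xi_B),
\]
the sum being over families $\mathcal B$ of disjoint nonempty subsets of $U$, and write $\Xi(z)=\Xi_V$. By Lemma~\ref{recursion} and induction, $\Xi(\one_U)=Z(U)$ for all $U\subset V$. Hence
\begin{equation}\label{ghost}
\Xi(z)=E_p\prod_C(1-\bar qz^C),
\end{equation}
since both sides are affine in each $z_v$ and agree on $\{0,1\}^V$. In particular $\Xi>0$ on $[0,1]^V$.

The next step is the classical sign property of the Mayer series; see Scott and Sokal (2005). Regard the $\xi_B$ as indeterminates. For any $v\in U$,
\[
\frac{\Xi_{U-v}}{\Xi_U}=\Bigl(1-\sum_{B:\,v\in B\subset U}\xi_B\frac{\Xi_{U\setminus B}}{\Xi_{U-v}}\Bigr)^{-1},
\]
and $\Xi_{U\setminus B}/\Xi_{U-v}$ is a product of ratios of the same form for smaller sets. By induction each such ratio is a formal power series with nonnegative coefficients, and then so is its logarithm. By telescoping, so is $-\log\Xi_V$. Collecting powers of $z$ gives
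\begin{equation}\label{mayer}
-\log\Xi(z)=\sum_\alpha b_\alpha z^\alpha,
\end{equation}
where $b_\alpha$ has the stated form by \eqref{monomials}. For fixed $z\in[0,1]^V$, the function $t\mapsto-\log\Xi(tz)$ is analytic near $[0,1]$ and has nonnegative Taylor coefficients at $0$. By Pringsheim's theorem its radius of convergence exceeds $1$. So \eqref{mayer} holds numerically on $[0,1]^V$.

Differentiating \eqref{ghost} and \eqref{mayer} in $z_v$ at $z=\one_V$, from the left, gives \eqref{mass}. Next take $z_v=e^{-(d_v+1)/L}$. By \eqref{ghost}, \eqref{mayer} and Jensen's inequality,
\[
\sum_\alpha b_\alpha\bigl(1-e^{-|\alpha|/L}\bigr)=\log\frac{\Xi(z)}{Z}\ge E_\phi\sum_C\log\bigl(1+\lambda(1-e^{-\vol(C)/L})\bigr).
\]
By \eqref{mass}, $\sum_\alpha b_\alpha|\alpha|=\lambda E_\phi\sum_C\vol(C)$. Also $\lambda x-\log(1+\lambda(1-e^{-x}))\le\lambda(1+\lambda)x^2/2$ for $x\ge0$. Subtracting, we obtain
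\[
\sum_\alpha b_\alpha\Bigl(\frac{|\alpha|}L-1+e^{-|\alpha|/L}\Bigr)\le\frac{\lambda(1+\lambda)}{2L^2}E_\phi\sum_C\vol(C)^2 .
\]
The bracket is nonnegative, and is at least $1/e$ when $|\alpha|>L$. This proves \eqref{large}.
\end{proof}

The proofs of the two theorems also use the variance bounds in Lemma~\ref{variance} below.

\begin{proof}[Proof of Theorem~\ref{general}]
Let $\Gamma_n$ index the monomials occurring in all the $b_\alpha$ for $G_n$. If $\gamma$ comes from $b_\alpha$, let $w_\gamma$ be that monomial with its coefficient, and let $|\gamma|=|\alpha|$. By \eqref{param} and Lemma~\ref{expansion}, \eqref{series} holds with $g_n=|E_n|\log(1+e^{\theta_1})$.

Condition 1 holds because $|E_n|\le N_n$. For Condition 2, note that
\[
\log w_\gamma=\text{constant}+i\log p+j\log\bar p+k\log q+l\log\bar q
\]
with $i+j+k+l\le|\gamma|$, and that the four logarithms are smooth on $\Theta$. Condition 3 holds because \eqref{mass} gives $\sum_\gamma|\gamma|w_\gamma\le\lambda N_n$. Part (a) now follows from Theorem~\ref{main}(a), applied along a subsequence on which $|E_n|/N_n$ converges.

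For (b) we check \eqref{tail}. In case (i), $E_\phi\sum_C\vol(C)^2\le N_nE_\phi\max_C\vol(C)=o(N_n^2)$, and we apply \eqref{large} with $L=\varepsilon N_n$.

In case (ii), order the vertices of the infinite graph once and for all. Then $b_\alpha$ is the same for all wired graphs whose set $V$ contains the support of $\alpha$. Its value is invariant under automorphisms, by \eqref{ghost} and \eqref{mayer}. By \eqref{mass}, $\sum_\alpha\alpha_vb_\alpha\le\lambda$, where the sum now runs over all finitely supported $\alpha$. There are finitely many orbits of vertices, so
\[
\eta(L)=\max_v\sum_{|\alpha|>L}\alpha_vb_\alpha\to0\qquad\text{as }L\to\infty.
\]
Since $\sum_{|\gamma|>L}|\gamma|w_\gamma\le N_n\eta(L)$, the sum in \eqref{tail} is at most $\eta(\varepsilon N_n)/\varepsilon$, which tends to zero. In both cases Theorem~\ref{main}(b) gives asymptotic normality.

If no vertex of $V_n$ has degree zero, Lemma~\ref{variance} gives $\sigma_n^2\ge cN_n$. Hence $(X_n-\mu_n)/\sigma_n$ converges to the standard normal law. Br\"and\'en and Huh [(2020), Theorem 4.10] show that for any matroid and $0<q\le1$ the homogenized polynomial $\sum_Aq^{-\operatorname{rank}(A)}\prod_{e\in A}x_e$ is Lorentzian. In particular the sequence $\sum_{|A|=j}q^{-\operatorname{rank}(A)}$ is log-concave in $j$. In the graph with $\partial$ identified to a point, $K=|V|-\operatorname{rank}(\omega)$. So the law of $X_n$ is log-concave, and its support is an interval. For such laws a central limit theorem with $\sigma_n\to\infty$ implies \eqref{llt}, by Bender [(1973), Lemma 2].
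\end{proof}

\begin{proof}[Proof of Theorem~\ref{lattice}]
Here $N_n=(2d+1)n^d$ and $|E_n|/n^d\to d$. Use the lexicographic order on $\Z^d$, so that the terms $w_\gamma$ are invariant under translation. Each translation class of terms has at most $n^d$ members in $\Gamma_n$, and has $(1-o(1))n^d$ members as $n\to\infty$. Choosing from each class a representative whose support contains the origin, we see from \eqref{mass} that the sum of $w_\gamma$ over the classes is at most $\lambda$.

By dominated convergence, $\psi_n/N_n$ converges on $\Theta$. For the same reason, and by Condition 2, the quantities in \eqref{WA} converge, and they never exceed their limits. Theorem~\ref{main} gives the twice differentiability of $f_d$ and part (b). Part (c) is contained in Theorem~\ref{general}(b).

For positive definiteness we use Lemma~\ref{variance}. The box contains at least $cn^d$ edge-disjoint unit squares for $n\ge2$, each of which is fully open with probability at least $p^4$. So $E_\phi R\ge cp^4n^d$. The box also contains an independent set of size at least $n^d/2$. Hence
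\[
\Var(y_1X_n+y_2K_n)\ge c'n^d\max\{y_1^2,(y_1-y_2)^2\},
\]
and the maximum is positive unless $y=0$.
\end{proof}

Let $R=X+K-|V|$, the cycle rank of $\omega$ when $\partial$ is identified to a point. Given all other edges, an edge is open with probability $p$ or $p'=p/(p+q\bar p)$, and $p<p'<1$.

\begin{lemma}\label{variance}
Let $I\subset V$ be an independent set of vertices with degrees in $[1,\Delta]$. There is $c=c(p,q,\Delta)>0$ such that for all $y\in\R^2$,
\[
\Var(y_1X+y_2K)\ge\max\bigl\{\bar p\,y_1^2\,E_\phi R,\ c\,(y_1-y_2)^2|I|\bigr\}.
\]
If no vertex of $V$ has degree zero, then $\Var(X)\ge c(p,q)N$ with $c(p,q)>0$.
\end{lemma}

\begin{proof}
Identify $\partial$ to a point. Scan the edges in a fixed order, keep each open edge that closes no cycle with those already kept, and condition on the resulting forest. This determines $K$. The edges whose endpoints are joined by earlier forest edges are then independently open with probability $p$, and all other edges outside the forest are closed. The number of open edges of the first kind is $R$, which gives the first bound.

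Next let $J$ be the set of vertices of $I$ with at most one open edge. Condition on $J$ and on all edges not meeting $J$. Each $v\in J$ is then independently either isolated, with weight $q$, or a leaf, with weight $d_vp/\bar p$. The two choices give values of $y_1X+y_2K$ differing by $y_1-y_2$. Since $\phi(v\in J)\ge(1-p')^\Delta$, the second bound follows.

For the last claim, note that $N\le2|E|+|V|$. If $|E|\ge2|V|/p$, then $E_\phi R\ge p|E|-|V|\ge p|E|/2\ge pN/6$. Otherwise $N\le5|V|/p$, and at least half the vertices of $V$ have degree at most $\Delta=8/p$. These contain an independent set of size at least $|V|/(2\Delta+2)$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{pf}

Fix $\theta\in\Theta$ and $\rho\in(0,1]$ such that the closed ball of radius $2\rho$ about $\theta$ lies in $\Theta$. Let $M$ be the constant for this ball. Constants $C$ depend only on $M$ and $\rho$. For $L\ge1$ put
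\[
\psi_n^L=g_n-\sum_{|\gamma|\le L}w_\gamma,\qquad
\tau_n(L)=\sum_{|\gamma|>L}w_\gamma(\theta).
\]
By Conditions 2 and 3, the series in $\psi_n^L$ may be differentiated termwise three times. Let $Q_n^L(t)$ be the second order Taylor polynomial of $t\mapsto\psi_n^L(\theta+t)$ at $0$. All three parts of the theorem rest on the following estimate.

\begin{lemma}\label{taylor}
Let $\varepsilon\in(0,1)$, $a\ge1$ and $0<\delta\le\rho/a$, and suppose that $L=\varepsilon/\delta^2\ge1$. Then for $|y|\le a$,
\begin{equation}\label{key}
\frac{|\psi_n(\theta+\delta y)-Q_n^L(\delta y)|}{N_n\delta^2}
\le Ca^3\sqrt\varepsilon+e^{Ma^2/(2\varepsilon)}\Bigl(\frac{M\tau_n(L)}{\varepsilon N_n\delta^2}\Bigr)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We first bound the third derivative of $\psi_n^L$ in a unit direction $e$, at a point $\vartheta$ with $|\vartheta-\theta|\le\rho$. Primes denote derivatives in this direction. With $\ell=\log w_\gamma$,
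\[
w_\gamma'''=w_\gamma\bigl(\ell'^3+3\ell'\ell''+\ell'''\bigr).
\]
Let $4^{k-1}<|\gamma|\le4^k$ with $k\ge0$, and let $h=\rho2^{-k}$. By Condition 2,
\[
\ell(\vartheta\pm he)\ge\ell(\vartheta)\pm h\ell'(\vartheta)-M/2,
\qquad
|\ell'^3+3\ell'\ell''+\ell'''|\le C8^k\exp(h|\ell'|).
\]
Consequently
\[
|w_\gamma'''(\vartheta)|\le C8^k\bigl(w_\gamma(\vartheta+he)+w_\gamma(\vartheta-he)\bigr).
\]
By Condition 3 at the two points $\vartheta\pm he$, the sum of the right side over this range of sizes is at most $C2^kN_n$. Summing over the $k$ with $4^{k-1}<L$ and using Condition 1 gives $|(\psi_n^L)'''(\vartheta)|\le CN_n\sqrt L$. Hence
\begin{equation}\label{small}
|\psi_n^L(\theta+\delta y)-Q_n^L(\delta y)|\le CN_n\sqrt L\,a^3\delta^3=Ca^3\sqrt\varepsilon\,N_n\delta^2.
\end{equation}

It remains to bound the terms with $|\gamma|>L$ at $\theta+\delta y$. Let $L'=1/(\varepsilon\delta^2)$. By Condition 3, those with $|\gamma|>L'$ contribute at most $M\varepsilon N_n\delta^2$. If $|\gamma|\le L'$, the bound on $\ell''$ gives
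\[
w_\gamma(\theta+\delta y)\le e^{Ma^2/(2\varepsilon)}\bigl(w_\gamma(\theta)\,w_\gamma(\theta+2\delta y)\bigr)^{1/2}.
\]
By the Cauchy--Schwarz inequality and Condition 3 at $\theta+2\delta y$,
\[
\sum_{L<|\gamma|\le L'}w_\gamma(\theta+\delta y)\le e^{Ma^2/(2\varepsilon)}\bigl(\tau_n(L)MN_n/L\bigr)^{1/2}.
\]
Adding these two bounds to \eqref{small} proves \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Evaluate $W_{n,s}$ and $A_{n,s}$ of \eqref{WA} at $\theta$, and let
\[
D_{n,s}=\frac1{N_n}\sum_{|\gamma|=s}w_\gamma(\theta)\nabla^2\log w_\gamma(\theta).
\]
The Hessian of $Q_n^L/N_n$ is
\begin{equation}\label{hessian}
H_n^L=\frac{\nabla^2g_n(\theta)}{N_n}-\sum_{s\le L}D_{n,s}-\sum_{s\le L}A_{n,s}.
\end{equation}
Conditions 2 and 3 give
\begin{equation}\label{bounds}
\sum_ssW_{n,s}\le M,\qquad\|D_{n,s}\|\le MsW_{n,s},\qquad0\le A_{n,s}\le M^2s^2W_{n,s}\,\mathrm{Id}.
\end{equation}
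In particular $H_n^L\le(M+M^2)\,\mathrm{Id}$ for all $n$ and $L$.

We use the following fact [Rockafellar (1970), Theorem 25.7]. If differentiable convex functions on an open convex set converge pointwise to a finite differentiable function, then their gradients converge uniformly on compact sets.

\medskip\noindent\emph{Part (a).}
Pass to a subsequence along which $\nabla^2g_n(\theta)/N_n$ converges and, for every $s$, the quantities $W_{n,s}$, $D_{n,s}$ and $A_{n,s}$ converge to limits $W_s$, $D_s$ and $A_s$. Then $H_n^L\to H^L$, say, for each $L$. By Fatou's lemma $\sum_ssW_s\le M$. Since $\tau_n(L')/N_n\le M/L'$ for all $n$ and $L'$,
\[
\lim_n\frac{\tau_n(L)}{N_n}=\sum_{s>L}W_s\le\frac{\eta(L)}L,
\qquad\text{where }\eta(L)=\sum_{s>L}sW_s\to0\text{ as }L\to\infty.
\]
For fixed $L$ the coefficients of $Q_n^L/N_n$ are bounded. Letting $n\to\infty$ in \eqref{key}, along a further subsequence if necessary, we obtain an affine function $\Lambda$, depending on $\delta$ and $\varepsilon$, such that for $|y|\le a$,
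\[
\Bigl|\frac{f(\theta+\delta y)}{\delta^2}-\Lambda(y)-\tfrac12y^TH^Ly\Bigr|
\le Ca^3\sqrt\varepsilon+\frac{e^{Ma^2/(2\varepsilon)}}{\varepsilon}\bigl(M\eta(\varepsilon/\delta^2)\bigr)^{1/2}.
\]
For fixed $a$ and $\varepsilon$, the last term tends to zero with $\delta$. We can therefore let $\varepsilon=\varepsilon(\delta)\to0$ so slowly that $L(\delta)=\varepsilon/\delta^2\to\infty$ and
\begin{equation}\label{peano}
\frac{f(\theta+\delta y)}{\delta^2}-\Lambda_\delta(y)=\tfrac12y^TH^{L(\delta)}y+o(1)\qquad\text{as }\delta\to0,
\end{equation}
uniformly for $y$ in bounded sets.

The function $f$ is convex, so \eqref{peano} gives
\begin{equation}\label{second}
0\le\frac{f(\theta+\delta y)+f(\theta-\delta y)-2f(\theta)}{\delta^2}=y^TH^{L(\delta)}y+o(1).
\end{equation}
By \eqref{bounds}, $\sum_sD_s$ converges absolutely. By \eqref{hessian} and \eqref{second}, the increasing partial sums of $\sum_sA_s$ are bounded, so this series converges too. Thus $H^L\to H$ as $L\to\infty$, for some $H$ with $0\le H\le(M+M^2)\,\mathrm{Id}$.

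By \eqref{second}, the two one-sided derivatives of $f$ at $\theta$ agree along every line. So the convex function $f$ is differentiable at $\theta$, and hence on all of $\Theta$, as $\theta$ was arbitrary. The left side of \eqref{peano} is then a differentiable convex function of $y$ that converges to $\frac12y^THy$. Its gradient converges to $Hy$ uniformly for $|y|\le1$. Subtracting the gradient at $y=0$ removes $\Lambda_\delta$ and gives
\[
\frac{\nabla f(\theta+\delta y)-\nabla f(\theta)}\delta\to Hy\qquad\text{uniformly for }|y|\le1.
\]
Hence $f$ is twice differentiable at $\theta$, with $\nabla^2f(\theta)=H$. The bound on $H$ shows that $\nabla^2f$ is locally bounded.

\medskip\noindent\emph{Part (b).}
Apply \eqref{key} with $\delta=N_n^{-1/2}$, so that $L=\varepsilon N_n$. By \eqref{tail}, the last term of \eqref{key} tends to zero for fixed $a$ and $\varepsilon$. Let $\varepsilon_n\to0$ so slowly that $L_n=\varepsilon_nN_n\to\infty$ and the right side of \eqref{key} tends to zero for each $a$. With $H_n=H_n^{L_n}$, there are affine functions $\Lambda_n$ such that
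\begin{equation}\label{mgf}
\psi_n\bigl(\theta+y/\sqrt{N_n}\bigr)-\Lambda_n(y)=\tfrac12y^TH_ny+o(1),
\end{equation}
uniformly for $y$ in bounded sets. The matrices $H_n$ are bounded above. As in \eqref{second}, convexity of $\psi_n$ gives $H_n\ge-o(1)\,\mathrm{Id}$, so they are bounded.

Consider any subsequence on which $H_n\to H$. The left side of \eqref{mgf} is convex and converges to $\frac12y^THy$, so its value and its gradient at $y=0$ tend to zero. Subtracting them yields
\[
\log E_\theta\exp\Bigl(\frac{y\cdot(Y_n-E_\theta Y_n)}{\sqrt{N_n}}\Bigr)
=\psi_n\Bigl(\theta+\frac y{\sqrt{N_n}}\Bigr)-\psi_n(\theta)-\frac{y\cdot\nabla\psi_n(\theta)}{\sqrt{N_n}}
\to\tfrac12y^THy
\]
for every $y$. Convergence of moment generating functions implies convergence of second moments, so $\Sigma_n\to H$ along this subsequence. It follows that $\Sigma_n-H_n\to0$ along the full sequence, and that $Y_n$ is asymptotically normal.

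\medskip\noindent\emph{Part (c).}
Since $W_{n,s}\le W_s$, we have $\tau_n(\varepsilon N_n)\le N_n\sum_{s>\varepsilon N_n}W_s\le\eta(\varepsilon N_n)/\varepsilon\to0$, which is \eqref{tail}. Every subsequence has a further subsequence as in the proof of (a). Along it, $\|D_{n,s}\|\le MsW_s$ and $0\le A_{n,s}\le A_s$, and both bounds were shown there to be summable in $s$. As $L_n\to\infty$, dominated convergence in \eqref{hessian} gives
\[
H_n\to\lim_{L\to\infty}H^L=\nabla^2f(\theta).
\]
Together with $\Sigma_n-H_n\to0$, this proves $\Sigma_n\to\nabla^2f(\theta)$.
\end{proof}

\end{document}
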